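\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\def\P{\mathcal{P}}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\G{\mathcal G}
\def\I{\mathcal I}
\def\U{\mathcal U}
\def\A{\mathcal A}
\def\e{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[The mean-field limit for singular forces and arbitrary data]{The mean-field limit for singular forces and arbitrary initial data by Moreau--Yosida renormalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
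We prove the mean-field limit for deterministic first order particle systems driven by any odd force with a singularity $|x|^{-\alpha}$, $\alpha<2$. The initial configurations are arbitrary: they need not be independent, separated or of bounded energy. For all times, every limit of the empirical measures solves the mean-field equation in a renormalized sense, and in the usual weak sense whenever its energy is finite. This extends the Delort--Schochet theory beyond $\alpha=1$, and gives global limits for generalized SQG vortices and Riesz gradient flows with no regularity assumption on the limit. We also prove a Dobrushin-type estimate around regular solutions, which in three dimensions covers all sub-Coulomb singularities. Both results fail at $\alpha=2$. At that endpoint we show that independent SQG point vortices converge to weak solutions as long as the limit stays bounded in some $L^p$, $p>2$. The proofs test the equation against Moreau--Yosida envelopes of an auxiliary $\lambda$-convex interaction energy.
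\end{abstract}

\maketitle

\section{Introduction}
We study the limit $N\to\infty$ of the deterministic particle system
\begin{equation}\label{eq:ode}
\dot x_i=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad i\in\{1,\dots,N\}.
\end{equation}
The positions lie in $\Omega$, which is either $\R^d$ or the torus $\T^d=\R^d/\mathbb Z^d$. The force $K:\Omega\to\R^d$ satisfies
\begin{equation}\label{H1}
K\text{ is odd and continuous away from }0,\qquad |K(x)|\le\kappa\min(|x|,1)^{-\alpha},
\end{equation}
and in particular $K(0)=0$. It may be attractive, repulsive or neither, and it need not be a gradient. Particles can therefore collide. By a solution of \eqref{eq:ode} we mean a family of locally absolutely continuous paths on $[0,\infty)$ with $\dot x_i=\frac1N\sum_jF_{ij}$ for a.e. $t$, where $F_{ij}=-F_{ji}$, and $F_{ij}=K(x_i-x_j)$ whenever $x_i\neq x_j$. This includes sticky collisions. We will also allow regularizations of $K$, for which solutions always exist.

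The empirical measure $\nu^N_t=\frac1N\sum_i\delta_{x_i(t)}$ is expected to converge to a solution of
\begin{equation}\label{eq:pde}
\partial_t\rho+\nabla\cdot\big((K*\rho)\rho\big)=0.
\end{equation}
As in the work of Delort \cite{Del} and Schochet \cite{Sch}, we call a narrowly continuous curve $\rho:[a,b]\to\P(\Omega)$ a \emph{weak solution} if it has finite energy,
\begin{equation}\label{eq:energy}
\int_a^b\iint_{0<|x-y|<1}|x-y|\,|K(x-y)|\;d\rho_t(x)d\rho_t(y)\,dt<\infty,
\end{equation}
and if for all $\phi\in C^2_b(\Omega)$ and $a\le t_1\le t_2\le b$,
\begin{equation}\label{eq:weak}
\int\phi\;d(\rho_{t_2}-\rho_{t_1})=\frac12\int_{t_1}^{t_2}\iint K(x-y)\cdot\big(\nabla\phi(x)-\nabla\phi(y)\big)\;d\rho_t d\rho_t\,dt .
\end{equation}

For Lipschitz forces, Dobrushin's estimate \cite{Dob} gives the limit for every convergent sequence of initial data. The same holds for gradient flows of $\lambda$-convex potentials \cite{AGS,CDFLS}. In that setting, and with diffusion, Carrillo, Delgadino and Pavliotis \cite{CDP} obtain the limit in $\P(\P(\Omega))$ in three steps: compactness, passage to the limit in a formulation common to the particle and continuum levels, and uniqueness. For singular forces the natural common formulation is \eqref{eq:weak}. When $\alpha>1$ its integrand is unbounded, and even a uniform energy bound does not prevent it from concentrating on the diagonal.

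We carry out the three steps for all $\alpha<2$ by moving the $\lambda$-convexity from the force to the test functions. Before evaluating $\phi$, we perform one implicit Euler step for an auxiliary attractive potential that behaves like $|x|$ at the origin. This step is a Lipschitz map that moves no point far. It also collapses to a single point every ball whose mass is large compared with its radius. The resulting nonlinear functional ignores the forces inside such a ball, because they sum to zero. The remaining pairs are no more crowded than pairs of points on a line, and $|x|^{1-\alpha}$ is integrable on a line exactly when $\alpha<2$. We call \emph{renormalized solutions} the curves along which these functionals obey the chain rule, see Definition~\ref{def:ren}. The notion makes sense for arbitrary probability measures.

We give $\P(\Omega)$ the narrow topology, metrized by
$$
d_1(\nu,\rho)=\sup\Big\{\int f\;d(\nu-\rho)\;:\;f\in C^1(\Omega),\ |f|\le1,\ |\nabla f|\le1\Big\}.
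$$

\begin{definition}\label{def:conv}
Let $\mu^N\in\P(\Omega^N)$ and $X\in\P(\P(\Omega))$. We write $\mu^N\to X$ if the law of the empirical measure under $\mu^N$ converges narrowly to $X$.
\end{definition}

For symmetric $\mu^N$ and $X=\delta_\rho$ this is Kac's chaos. We can now state the main result.

\begin{theorem}\label{thm:main}
Let $0\le\alpha<2$. Let $K$ and $K_N$ satisfy \eqref{H1} with the same constants, and let $K_N\to K$ locally uniformly away from the origin; the choice $K_N=K$ is allowed. Consider any random solution of \eqref{eq:ode} with force $K_N$, let $\mu^N(t)$ be its law at time $t$, and assume that $\mu^N(0)\to X_0$.
\begin{itemize}
\item[(i)] The laws of $\nu^N$ are tight in $C([0,\infty);\P(\Omega))$, and every limit point is concentrated on renormalized solutions of \eqref{eq:pde}. A renormalized solution is a weak solution on every interval where \eqref{eq:energy} holds.
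\item[(ii)] Assume moreover that
\begin{equation}\label{H2}
K\in C^1(\Omega\setminus\{0\}),\qquad|\nabla K(x)|\le\kappa\min(|x|,1)^{-\alpha-1}.
\end{equation}
Let $\rho$ be a weak solution on $[0,T]$ such that, for some $\gamma>\alpha+1$ and $A_0<\infty$,
\begin{equation}\label{eq:morrey}
\rho_t(B(x,r))\le A_0r^\gamma\qquad\text{for all }t\in[0,T],\ x\in\Omega,\ r>0.
\end{equation}
Then there is $C=C(d,\alpha,\gamma,\kappa,A_0,T)$ such that every renormalized solution $\nu$, and in particular the empirical measure of any solution of \eqref{eq:ode}, satisfies
\begin{equation}\label{eq:dobrushin}
\sup_{t\in[0,T]}d_1(\nu_t,\rho_t)\le C\,d_1(\nu_0,\rho_0)^{1/(\gamma+1)} .
\end{equation}
Consequently, if $X_0$-a.e. $\rho_0$ is the initial value of such a solution $S_t\rho_0$, then
$$
\mu^N(t)\to(S_t)_\#X_0\qquad\text{for every }t\in[0,T].
$$
\end{itemize}
\end{theorem}

For conservative and dissipative Riesz flows the energy condition propagates, and we obtain weak solutions for all times.

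\begin{corollary}\label{cor:riesz}
Let $\Omega=\R^d$, $0<s<1$ and $K=-\mathbb M\nabla|x|^{-s}$, where the matrix $\mathbb M$ satisfies $\mathbb M\zeta\cdot\zeta\ge0$ for all $\zeta$. Assume that $\mu^N(0)\to X_0$ and that the initial energies $N^{-2}\sum_{i\ne j}|x_i-x_j|^{-s}$ are a.s. finite and tight. Then \eqref{eq:ode} has a global solution, and every limit point of the laws of $\nu^N$ is concentrated on weak solutions of \eqref{eq:pde} on $[0,\infty)$.
\end{corollary}

For $d=2$ and $\mathbb M$ the rotation by $\pi/2$, this is Schochet's theorem on point vortices for the generalized surface quasi-geostrophic (SQG) equations strictly between Euler and SQG. For $\mathbb M=\mathrm{Id}$, the limit is the porous medium equation with fractional pressure \cite{CV}.

The threshold $\alpha=2$ is optimal, even for repulsive gradient flows and smooth limiting data.

\begin{theorem}\label{thm:sharp}
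Let $\Omega=\T^d$, $d\ge2$ and $\alpha\ge2$. Let $K=-\nabla g$, where $g$ is smooth away from $0$ and even in each coordinate, and assume that $K(x)-x|x|^{-\alpha-1}$ is bounded near $0$. Let $\rho_0$ be a smooth positive probability density depending only on the first coordinate. Then there are collision-free solutions of \eqref{eq:ode}, with $N\to\infty$ along a subsequence, such that $\nu^N_0\to\rho_0$, while $\nu^N_t$ converges to the Lebesgue measure for every $t>0$.
\end{theorem}

This includes the Coulomb force on $\T^3$. For volume preserving flows with random data, part of the endpoint can be recovered.

\begin{theorem}\label{thm:sqg}
Let $\Omega=\T^2$ and $K=\nabla^\perp g$, where $g$ is the Green function of $(-\Delta)^{1/2}$, so that \eqref{eq:pde} is the SQG equation. Let the initial positions be independent, with a common density $\rho_0$ such that $\int\rho_0\log\rho_0$ and $\iint|x-y|^{-1}d\rho_0d\rho_0$ are finite. For every $T>0$ the laws of $\nu^N$ are tight in $C([0,T];\P(\T^2))$. Under any limit point, almost every curve $\rho$ is a weak solution on each interval $[a,b]$ on which
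\begin{equation}\label{eq:nocusp}
\lim_{r\to0}\ \sup_{t\in[a,b],\,x\in\T^2}\ \frac{\rho_t(B(x,r))}{r}=0 .
\end{equation}
In particular this holds if $\rho\in L^\infty(a,b;L^p)$ for some $p>2$.
\end{theorem}

\begin{remark}\
\begin{itemize}
\item Condition \eqref{eq:morrey} holds for solutions bounded in $L^p$ with $d(1-1/p)>\alpha+1$. This is the class used for the aggregation equation in \cite{BLR,CCH}. For $d=3$ and bounded solutions it allows every $\alpha<2$.
\item If $\alpha\le1$, then \eqref{eq:energy} is automatic. The limit solves \eqref{eq:weak} even when it has atoms, so no diagonal defect measure in the sense of \cite{Pou} is needed.
\item Proposition~\ref{prop:stab} gives a linear rate in place of \eqref{eq:dobrushin} when $\nu_0$ is well spread above a given scale.
\item We do not claim uniqueness of renormalized solutions outside the setting of part (ii), and we have not been able to remove \eqref{eq:nocusp}. Diffusion and signed intensities are not treated here.
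\end{itemize}
\end{remark}

Let us compare with earlier work on \eqref{eq:ode}. The trajectory estimates of Hauray \cite{Hau} and of Carrillo, Choi and Hauray \cite{CCH} cover $\alpha<d-1$, under a condition relating the initial error to the minimal distance between particles. The modulated energy method \cite{Due,Ser,NRS,JQWZ} reaches Coulomb and super-Coulomb interactions of Riesz type. It requires convergence of the initial energies and a sufficiently regular limit. Nguyen and Serfaty \cite{NS} have recently treated general forces up to the Coulomb singularity under quantitative assumptions on the initial configuration, and the duality method of \cite{BDJ} treats square integrable forces with independent data. Several of these results allow $\alpha\ge2$ or forces that are not odd, so they are not contained in ours. On the line, convexity survives the singularity \cite{BO}. For $d\ge2$ and $\alpha>1$ we know of no earlier published result for arbitrary configurations, or for limits that are merely weak solutions of finite energy. For second order systems, which we do not address, see \cite{DJ,HL}.

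The method has several antecedents. Modifying test functions near a small concentration set is the idea behind the concentration-cancellation of DiPerna and Majda \cite{DM}. Vector fields that ignore the internal coordinates of clusters were introduced by Graf \cite{Gra} in $N$-body scattering. The Moreau--Yosida envelope in Wasserstein space is a basic tool of \cite{AGS}, and the collapse produced by the potential $|x|$ is studied in \cite{CDFLS}. In statistics, the implicit step for this potential is known as sum-of-norms clustering \cite{HJBV}, and Lemma~\ref{lem:env}(ii) is a version of the cluster recovery criterion of \cite{PDJB}.

Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:env} constructs the test functionals. In Section~\ref{sec:ren} we define renormalized solutions and prove their compactness. Section~\ref{sec:stab} contains the stability estimate and the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:riesz}. Theorems~\ref{thm:sharp} and~\ref{thm:sqg} are proved in Section~\ref{sec:end}.

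\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
On $\T^d$, $|x|$ is the distance to the origin. Functions on the torus are viewed as periodic functions on $\R^d$, and maps $w$ are understood to have $w-\mathrm{id}$ periodic. Differences of nearby points are computed with their nearest lifts. Balls $B(x,r)$ are open. For $\nu\in\P(\Omega)$ we set
$$
m_\nu(r)=\sup_{x\in\Omega}\nu\big(\overline{B(x,r)}\big).
$$
By tightness and the portmanteau theorem, $\nu\mapsto m_\nu(r)$ is upper semicontinuous. Testing with a cutoff function gives
\begin{equation}\label{eq:mcomp}
m_\nu(r)\le m_\rho(2r)+r^{-1}d_1(\nu,\rho)\qquad\text{for }0<r\le1 .
\end{equation}
We fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and we write
$$
K^r(x)=\big(1-\chi(|x|/r)\big)K(x).
$$
This kernel is odd, bounded and continuous. We denote by $j_r$ a standard mollifier supported in $B(0,r)$.

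\subsection{Envelopes of test functions}
Let $c_0\le1/100$ be a positive absolute constant, to be fixed in the proof of Lemma~\ref{lem:loc}. Let $\A$ be the set of $\phi\in C^2_b(\Omega)$ with $|\nabla\phi|\le c_0$ and $|D^2\phi|\le c_0$. For $\phi\in\A$ we define
$$
\phi^*(x)=\min_{z}\Big\{\frac12|z-x|^2+\phi(z)\Big\},\qquad p_\phi=(\mathrm{id}+\nabla\phi)^{-1}.
$$
The minimum is attained at $p_\phi(x)$, and $\nabla\phi^*=\mathrm{id}-p_\phi=\nabla\phi\circ p_\phi$. The map $p_\phi$ changes distances by a factor between $(1+c_0)^{-1}$ and $(1-c_0)^{-1}$.

\begin{lemma}\label{lem:star}
If $\rho$ satisfies \eqref{eq:energy}, and \eqref{eq:weak} holds with $\phi^*$ in place of $\phi$ for all $\phi\in\A$, then $\rho$ is a weak solution.
\end{lemma}
\begin{proof}
Let $\phi\in C_b^2$. As $\e\to0$, the functions $\e^{-1}(\e\phi)^*$ converge uniformly to $\phi$. Their gradients $\nabla\phi\circ p_{\e\phi}$ are uniformly Lipschitz and converge uniformly to $\nabla\phi$. The claim follows by dominated convergence.
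\end{proof}

\subsection{The auxiliary potential}
Given a strength $\Lambda>0$ and a range $0<R\le1/20$, let
$$
W(z)=-\frac{\Lambda}{2R}(R-|z|)_+^2 .
$$
In $B(0,R)$ it equals $\Lambda|z|-\frac{\Lambda}{2R}|z|^2$ up to a constant, and it is $C^1$ away from the origin. Therefore, in the sense of distributions,
\begin{equation}\label{eq:W}
|\nabla W|\le\Lambda\mathbf 1_{B(0,R)},\qquad D^2W\ge-\frac\Lambda R\mathbf 1_{B(0,R)}\,\mathrm{Id}.
\end{equation}
The subgradients of $W$ at $a$ are the vectors $z=\Lambda(1-|a|/R)_+\hat a$. Here $\hat a=a/|a|$ if $a\ne0$, and $\hat a$ is any vector of norm at most one if $a=0$. The directional derivative $W'(a;h)=\max_{z\in\partial W(a)}z\cdot h$ is subadditive in $h$. If $z\in\partial W(a)$, $z'\in\partial W(a')$ and $|a|,|a'|\le8R$, then
\begin{equation}\label{eq:sub}
(z'-z)\cdot(a-a')\le\frac\Lambda R|a-a'|^2,\qquad\max(|a|,|a'|)\,|z-z'|\le10\Lambda|a-a'|.
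\end{equation}
The first inequality is the $(-\Lambda/R)$-convexity of $W$. The second follows from $|z-z'|\le\Lambda|\hat a-\hat a'|+\frac\Lambda R|a-a'|$ and $\max(|a|,|a'|)|\hat a-\hat a'|\le2|a-a'|$.

\section{Exploiting the Collapse of Clusters}\label{sec:env}
The force $K$ plays no role in this section. We fix $\Lambda$ and $R$, and consider the open set
$$
\U=\U_{\Lambda,R}=\{\nu\in\P(\Omega):\eta(\nu)<c_0\},\qquad\eta=\eta(\nu)=\frac{\Lambda\,m_\nu(4R)}{R}.
$$
Note that $\U=\P(\Omega)$ if $\Lambda<c_0R$. For $\nu\in\U$ and $\phi\in\A$ we define
\begin{equation}\label{eq:min}
\mathcal E(\nu,\phi)=\min_{|w-p_\phi|\le R}\left\{\int\Big(\frac12|w(x)-x|^2+\phi(w(x))\Big)d\nu+\frac12\iint W\big(w(x)-w(y)\big)\,d\nu d\nu\right\},
\end{equation}
where the minimum is over Borel maps $w$. We write $w_\phi$ for the minimizer, and $w_0$ when $\phi=0$. Our test functional and its gradient are
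$$
\G(\nu,\phi)=\mathcal E(\nu,\phi)-\mathcal E(\nu,0),\qquad\xi=w_0-w_\phi .
$$
Their properties are collected in two lemmas. The key one is (ii) below.

\begin{lemma}\label{lem:env}
Problem \eqref{eq:min} has a unique minimizer in $L^2(\nu)$. It has an everywhere defined representative such that the following holds.
\begin{itemize}
\item[(i)] The map $w_\phi$ is $2$-Lipschitz and $|w_\phi-p_\phi|\le2\eta R$. In particular, $\xi$ is $4$-Lipschitz.
\item[(ii)] For every $x\in\supp\nu$ and $0<r\le R$,
\begin{equation}\label{eq:fuse}
\nu\big(\{y\in B(x,r):\xi(y)\ne\xi(x)\}\big)\le\frac{4r}{\Lambda}.
\end{equation}
\item[(iii)] We have $|\G(\nu,\phi)-\int\phi^*d\nu|\le\eta R^2$ and $|\xi-\nabla\phi^*|\le4\eta R$. If $|\nabla\phi|\le R/2$, then
\begin{equation}\label{eq:sand}
\int\phi\circ w_\phi\;d\nu\le\G(\nu,\phi)\le\int\phi\circ w_0\;d\nu .
\end{equation}
\item[(iv)] If $\nu_n\to\nu$ in $\U$ and $\phi_n\to\phi$ in $C^1_b$, with $\phi_n,\phi\in\A$, then $\G(\nu_n,\phi_n)\to\G(\nu,\phi)$. The minimizers are precompact for locally uniform convergence, and all their limits agree with $w_\phi$ on $\supp\nu$.
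\end{itemize}
\end{lemma}

\begin{proof}
\textit{Step 1. Convexity.} If $w$ is a competitor and $|x-y|>4R$, then $|w(x)-w(y)|>R$. Thus only pairs with $|x-y|\le4R$ contribute to the double integral. We have
$$
\iint_{|x-y|\le4R}|h(x)-h(y)|^2d\nu d\nu\le4m_\nu(4R)\int|h|^2d\nu .
$$
By \eqref{eq:W}, the functional in \eqref{eq:min} is therefore $(1-c_0-2\eta)$-convex as a function of $w-\mathrm{id}\in L^2(\nu)$. It is also continuous, so it has a unique minimizer $w$. If $h$ is bounded and $w+\e h$ is a competitor for small $\e>0$, then
\begin{equation}\label{eq:var}
0\le\int\big(w-x+\nabla\phi(w)\big)\cdot h\;d\nu+\frac12\iint W'\big(w(x)-w(y);h(x)-h(y)\big)\,d\nu d\nu .
\end{equation}

\textit{Step 2. Proof of (i).} Let $\tilde\nu=w_\#\nu$. The constraint gives $m_{\tilde\nu}(R)\le m_\nu(4R)$. By \eqref{eq:W}, the function $W*\tilde\nu$ is $\eta R$-Lipschitz and $(-\eta)$-convex. Hence
$$
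f_x(z)=\tfrac12|z-x|^2+\phi(z)+W*\tilde\nu(z)
$$
is $\frac12$-convex, and its minimizer $q(x)$ is $2$-Lipschitz in $x$. The optimality condition reads $q(x)=p_\phi(x-\zeta)$ for some $|\zeta|\le\eta R$. So $|q-p_\phi|\le2\eta R$, and $q$ is a competitor.

We take $h=q-w$ in \eqref{eq:var} and use $W'(a;h_1-h_2)\le W'(a;h_1)+W'(-a;h_2)$. This gives
$$
0\le\int f_x'\big(w(x);q(x)-w(x)\big)d\nu(x)\le\int\big(f_x(q(x))-f_x(w(x))\big)d\nu(x).
$$
Therefore $w=q$ $\nu$-a.e., and we take $w_\phi=q$. The constraint is not saturated, so \eqref{eq:var} holds for every bounded $h$.

\textit{Step 3. Proof of (ii).} Let $B=B(x_0,r)$, with $x_0\in\supp\nu$ and $r\le R$. We may assume that $\Lambda\nu(B)>4r$. Since $\nu\in\U$, this forces $r\le R/8$. Let $\bar w$ be the $\nu$-average of $w=w_\phi$ on $B$, and take $h=(\bar w-w)\mathbf 1_B$ in \eqref{eq:var}. With
$$
f(z)=\tfrac12|z|^2+\phi(z)+\int_{B^c}W(z-w(y))\,d\nu(y),\qquad a=w(x)-w(y),
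$$
the inequality becomes
$$
0\le\int_Bf'(w;\bar w-w)\,d\nu+\int_B(x-x_0)\cdot(w-\bar w)\,d\nu+\frac12\iint_{B\times B}W'(a;-a)\,d\nu d\nu .
$$
As in Step 2, $f$ is convex. The first term is thus at most $\int_B(f(\bar w)-f(w))d\nu$, which is nonpositive by Jensen's inequality. In the last term $|a|\le4r\le R/2$, so $W'(a;-a)\le-\Lambda|a|/2$. Since $\iint_{B\times B}|a|\ge\nu(B)\int_B|w-\bar w|$, we obtain
$$
0\le\Big(r-\frac{\Lambda\nu(B)}4\Big)\int_B|w-\bar w|\,d\nu .
$$
Hence the continuous map $w_\phi$ is constant on $B\cap\supp\nu$. The same applies to $w_0$, and the set in \eqref{eq:fuse} is null.

\textit{Step 4. Proof of (iii) and (iv).} For every competitor the interaction term lies in $[-\eta R^2/4,0]$. The other term has minimum $\int\phi^*d\nu$, attained at $p_\phi$. This gives the first bound in (iii), and the second follows from (i). If $|\nabla\phi|\le R/2$, each of $w_0$ and $w_\phi$ is a competitor in the problem defining the other. Comparing the values gives \eqref{eq:sand}.

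For (iv), precompactness follows from (i). Let $w$ be a locally uniform limit of the minimizers. By tightness, the minimal values converge along the same subsequence to the value of $w$ in the problem for $(\nu,\phi)$. On the other hand, $w_\phi$ is continuous and is a competitor for $(\nu_n,\phi_n)$ when $n$ is large. So $\limsup\mathcal E(\nu_n,\phi_n)\le\mathcal E(\nu,\phi)$, and $w$ is the minimizer.
\end{proof}

The second lemma shows that $\xi$ decays exponentially away from the support of $\nabla\phi$, and that it acts like $\nabla\phi$ on Lipschitz vector fields.

\begin{lemma}\label{lem:loc}
There is an absolute constant $C$ such that, for every $R^{-1}$-Lipschitz function $\ell\ge0$,
\begin{equation}\label{eq:agmon}
\int|\xi|^2e^{\ell}\,d\nu\le C\int|\nabla\phi\circ w_\phi|^2e^{\ell}\,d\nu .
\end{equation}
Moreover, for every bounded $L$-Lipschitz vector field $u$,
\begin{equation}\label{eq:drift}
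\int\xi\cdot(u\circ w_\phi)\,d\nu\le\int(u\cdot\nabla\phi)\circ w_\phi\,d\nu+10L\eta R\int|\xi|\,d\nu .
\end{equation}
\end{lemma}

\begin{proof}
Write $a=w_0(x)-w_0(y)$ and $a'=w_\phi(x)-w_\phi(y)$, so that $a-a'=\xi(x)-\xi(y)$. We add \eqref{eq:var} for $w_\phi$ in the direction $h$ to \eqref{eq:var} for $w_0$ in the direction $-h$:
\begin{equation}\label{eq:two}
\int(\xi-\nabla\phi\circ w_\phi)\cdot h\,d\nu\le\frac12\iint_{|x-y|\le4R}\max_{z,z'}\,(z'-z)\cdot\big(h(x)-h(y)\big)\,d\nu d\nu .
\end{equation}
Here $z\in\partial W(a)$, $z'\in\partial W(a')$, and $|a|,|a'|\le8R$.

For $h=u\circ w_\phi$ we have $|h(x)-h(y)|\le L|a'|$. By \eqref{eq:sub} the integrand is at most $10L\Lambda(|\xi(x)|+|\xi(y)|)$, which gives \eqref{eq:drift}.

To prove \eqref{eq:agmon} we may assume that $\ell$ is bounded, by monotone convergence. We take $h=\omega\xi$ with $\omega=e^{\ell\circ w_0}$. For $|x-y|\le4R$ the ratio $\omega(x)/\omega(y)$ lies in $[e^{-8},e^8]$, and
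$$
h(x)-h(y)=\omega(x)(a-a')+(\omega(x)-\omega(y))\xi(y),\qquad|\omega(x)-\omega(y)|\le e^8\omega(x)\frac{|a|}R .
$$
By \eqref{eq:sub}, the integrand in \eqref{eq:two} is at most $C_1\frac\Lambda R\big(\omega(x)|\xi(x)|^2+\omega(y)|\xi(y)|^2\big)$, with $C_1$ absolute. The right-hand side of \eqref{eq:two} is then at most $C_1c_0\int\omega|\xi|^2d\nu$. We fix $c_0$ so that $C_1c_0\le1/2$. The Cauchy--Schwarz inequality gives $\int\omega|\xi|^2\le4\int\omega|\nabla\phi\circ w_\phi|^2$. Finally, $|\ell\circ w_0-\ell|\le1$.
\end{proof}

\section{Renormalized Solutions and Compactness}\label{sec:ren}
In this section $K$ satisfies \eqref{H1} with $\alpha<2$, and we set $\theta=1-\alpha/2\in(0,1]$. Formally, the derivative of $\G(\cdot,\phi)$ along \eqref{eq:pde} is
$$
\I(\nu,\phi)=\frac12\iint K(x-y)\cdot\big(\xi(x)-\xi(y)\big)\,d\nu d\nu .
$$
This integral converges absolutely and uniformly in $\nu$, even when $\nu$ has infinite energy.

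\begin{lemma}\label{lem:near}
There is $C=C(\alpha,\kappa)$ such that for $\nu\in\U$, $\phi\in\A$ and $0<r\le R$,
\begin{equation}\label{eq:near}
\iint_{|x-y|<r}|K(x-y)|\,|\xi(x)-\xi(y)|\,d\nu d\nu\le\frac{Cr^\theta}{\Lambda}\int|\xi|^\theta d\nu .
\end{equation}
Consequently $\I$ is bounded for fixed $\Lambda$ and $R$. It is jointly continuous in $\nu\in\U$, in $\phi\in\A$ for the $C^1_b$ norm, and in $K$ for locally uniform convergence away from $0$ under \eqref{H1}.
\end{lemma}

\begin{proof}
We have $|\xi(x)-\xi(y)|\le(4|x-y|)^{1-\theta}(|\xi(x)|^\theta+|\xi(y)|^\theta)$, and only pairs with $\xi(x)\ne\xi(y)$ contribute. By symmetry it suffices to treat the term with $|\xi(x)|^\theta$. Let $r_k=2^{-k}r$. By \eqref{eq:fuse}, the integral in $y$ over $r_{k+1}\le|x-y|<r_k$ is at most
$$
Cr_k^{1-\theta-\alpha}\,\frac{4r_k}\Lambda\,|\xi(x)|^\theta=\frac{4Cr_k^\theta}{\Lambda}|\xi(x)|^\theta .
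$$
Summing over $k\ge0$ gives \eqref{eq:near}. Since $|\xi|\le1$, replacing $K$ by $K^r$ changes $\I$ by at most $Cr^\theta/\Lambda$. With $K^r$ in place of $K$, continuity follows from Lemma~\ref{lem:env}(iv) and tightness.
\end{proof}

We call $(\phi_t)$ a \emph{test family} if $\phi_t\in\A$ for each $t$, and $\partial_t\phi$ and $\nabla\partial_t\phi$ are bounded and continuous.

\begin{definition}\label{def:ren}
A curve $\nu\in C([0,\infty);\P(\Omega))$ is a renormalized solution of \eqref{eq:pde} if
\begin{equation}\label{eq:ren}
\G(\nu_b,\phi_b)-\G(\nu_a,\phi_a)=\int_a^b\left(\int\partial_t\phi_t\circ w_{\phi_t}\,d\nu_t+\I(\nu_t,\phi_t)\right)dt
\end{equation}
for all $\Lambda>0$ and $R\le1/20$, every interval $[a,b]$ on which $\nu_t\in\U_{\Lambda,R}$, and every test family.
\end{definition}

We first check that the particle system satisfies this formulation exactly.

\begin{lemma}\label{lem:chain}
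The empirical measure of any solution of \eqref{eq:ode} satisfies \eqref{eq:ren}. This does not require $\alpha<2$.
\end{lemma}

\begin{proof}
Let $E(t)=\mathcal E(\nu^N_t,\phi_t)$ and $w_i=w_{\phi_t}(x_i(t))$. The value of \eqref{eq:min} is unchanged if coincident particles are allowed to have different images. Indeed, the labelled problem is strictly convex by the computation in Step 1 above, and it is invariant under exchanging such particles.

By Lemma~\ref{lem:env}(i), the points $(w_i)$ are a competitor at every time $t'$ close enough to $t$, uniformly on $[a,b]$. Therefore
$$
E(t')-E(t)\le\frac1N\sum_i\Big(\frac12|w_i-x_i(t')|^2-\frac12|w_i-x_i(t)|^2+\phi_{t'}(w_i)-\phi_t(w_i)\Big).
$$
Exchanging $t$ and $t'$ shows that $E$ is absolutely continuous. Letting $t'\to t$ from both sides, we find for a.e. $t$
$$
E'(t)=\frac1N\sum_i\big((x_i-w_i)\cdot\dot x_i+\partial_t\phi_t(w_i)\big).
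$$
We subtract the same identity for $\phi=0$. By antisymmetry,
$$
\frac1N\sum_i\xi(x_i)\cdot\dot x_i=\frac1{2N^2}\sum_{i,j}F_{ij}\cdot\big(\xi(x_i)-\xi(x_j)\big)=\I(\nu^N_t,\phi_t),
$$
since coincident pairs do not contribute.
\end{proof}

\begin{proposition}[compactness]\label{prop:comp}
Let $\nu^n$ be renormalized solutions for forces $K_n$ that satisfy \eqref{H1} with the same constants. If $\{\nu^n_0\}$ is tight, then $\{\nu^n\}$ is precompact in $C([0,\infty);\P(\Omega))$. If in addition $K_n\to K$ locally uniformly away from $0$, every limit is a renormalized solution for $K$.
\end{proposition}

\begin{proof}
Take $R=1/20$ and $\Lambda<c_0R$, so that $\U=\P(\Omega)$. Let $\phi\in\A$ and $G=\|\nabla\phi\|_\infty$. By \eqref{eq:agmon} with $\ell=0$ we have $\int|\xi|^2d\nu\le CG^2$, so $|\I|\le CG^\theta/\Lambda$ by \eqref{eq:near}. By \eqref{eq:sand} and Lemma~\ref{lem:env}(i), $|\G-\int\phi\,d\nu|\le G(G+2\Lambda)$. Thus \eqref{eq:ren} yields
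\begin{equation}\label{eq:equi}
\Big|\int\phi\;d(\nu^n_t-\nu^n_s)\Big|\le2G(G+2\Lambda)+\frac{CG^\theta}{\Lambda}|t-s| .
\end{equation}
On $\R^d$, the choice $\phi=1-\chi(|x|/M)$ with $M\to\infty$ gives tightness on bounded time intervals.

Next, let $|f|,|\nabla f|\le1$ and $0<\delta<1$. We use \eqref{eq:equi} with $\phi=c\delta\,f*j_\delta$ and $\Lambda=c\delta$, where $c$ is a small constant. This gives $d_1(\nu^n_t,\nu^n_s)\le C\delta+C\delta^{-2}|t-s|$. The curves are equicontinuous, and the Arzel\`a--Ascoli theorem applies.

Finally, let $\nu^n\to\nu$ along a subsequence, and let $\Lambda$, $R$ be arbitrary. If $\nu_t\in\U$ on $[a,b]$, then the same holds for $\nu^n$ with $n$ large, because $\U$ is open. We pass to the limit in \eqref{eq:ren} by Lemma~\ref{lem:env}(iv), Lemma~\ref{lem:near} and dominated convergence.
\end{proof}

\begin{proposition}[consistency]\label{prop:cons}
A renormalized solution that satisfies \eqref{eq:energy} is a weak solution on $[a,b]$.
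\end{proposition}

\begin{proof}
Take $R=1/20$ and $\phi\in\A$, and let $\Lambda\to0$ in \eqref{eq:ren}. By Lemma~\ref{lem:env}(iii), $\G\to\int\phi^*d\nu$ and $\xi\to\nabla\phi^*$ uniformly. Since $|\xi(x)-\xi(y)|\le\min(4|x-y|,2)$, condition \eqref{eq:energy} allows us to use dominated convergence. We obtain \eqref{eq:weak} for $\phi^*$, and conclude by Lemma~\ref{lem:star}.
\end{proof}

\section{Weak--Strong Stability and Proof of Theorem~\ref{thm:main}}\label{sec:stab}
We now assume \eqref{H1} and \eqref{H2} with $\alpha<2$, and fix $\gamma>\alpha+1$. The aim of this section is the following estimate. It assumes nothing about $\nu_0$ below the scale $R$.

\begin{proposition}[stability]\label{prop:stab}
Let $\rho$ be a weak solution satisfying \eqref{eq:morrey}. There is $C=C(d,\alpha,\gamma,\kappa,A_0,T)$ with the following property. If $R>0$ and $\nu$ is a renormalized solution with
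$$
d_1(\nu_0,\rho_0)\le R,\qquad m_{\nu_0}(r)\le A_0r^\gamma\quad\text{for all }r\ge R,
$$
then $d_1(\nu_t,\rho_t)\le CR$ for all $t\in[0,T]$.
\end{proposition}

We first show that, at resolution $R$, a renormalized solution is transported by the truncated field
$$
u_t=K^R*\nu_t .
$$
The error is $o(R)$, and it is proportional to the mass near the support of the test function. Set $\sigma=(\gamma-\alpha-1)/3>0$.

\begin{lemma}\label{lem:coarse}
Given $A$, $L$ and $T$, there are $R_0>0$ and $C$ such that the following holds for $R\le R_0$ and $\tau\le T$. Let $\nu$ be a renormalized solution such that, on $[0,\tau]$, $u_t$ is $L$-Lipschitz and $m_{\nu_t}(r)\le Ar^\gamma$ for $r\ge R$. Let $\psi_t\in C^2_b$, with $\partial_t\psi$ and $\nabla\partial_t\psi$ bounded and continuous, satisfy for some constant $\beta$
$$
|\nabla\psi|\le1,\qquad|D^2\psi|\le R^{-1},\qquad\partial_t\psi+u\cdot\nabla\psi\le\beta .
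$$
If $\nabla\psi_t$ vanishes outside a set $\Sigma_t$, then
$$
\int\psi_\tau\,d\nu_\tau\le\int\psi_0\,d\nu_0+\beta\tau+CR^{1+\sigma}\mathfrak m,\qquad\mathfrak m=\sup_{t\le\tau}\int\exp\Big(-\frac{\theta\dist(x,\Sigma_t)}{2R}\Big)d\nu_t .
$$
\end{lemma}

\begin{proof}
We use \eqref{eq:ren} with
$$
\e=R^\sigma,\qquad\Lambda=\e R^{1-\gamma},\qquad\phi=\e R\,\psi .
$$
Then $\eta(\nu_t)\le4^\gamma A\e$. For small $R$ we therefore have $\nu_t\in\U$, and $\phi$ is a test family with $|\nabla\phi|\le R/2$. The maps $w_0$ and $w_\phi$ move points by at most $C\e R\le R$.

Let $\ell=\dist(\cdot,\Sigma_t)/R$. The functions $\nabla\phi\circ w_\phi$, $\phi\circ w_\phi-\phi$ and $\phi\circ w_0-\phi$ vanish where $\ell>1$, and $\nu_t(\ell\le1)\le e\,\mathfrak m$. Hence \eqref{eq:sand} and \eqref{eq:agmon} give
\begin{equation}\label{eq:c1}
\Big|\G(\nu_t,\phi_t)-\int\phi_t\,d\nu_t\Big|\le C(\e R)^2\mathfrak m,\qquad\int|\xi|^2e^\ell\,d\nu_t\le C(\e R)^2\mathfrak m .
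\end{equation}
For $v\ge0$ and $0<p<2$ we have $v^p\le v^2e^\ell+e^{-p\ell/(2-p)}$. Taking $v=|\xi|/(\e R)$, we find
\begin{equation}\label{eq:c2}
\int|\xi|^p\,d\nu_t\le C(\e R)^p\,\mathfrak m\qquad\text{for }p\in\{\theta,1\}.
\end{equation}

We split $K=K^R+(K-K^R)$ in $\I$. By \eqref{eq:near} and \eqref{eq:c2}, the second part contributes at most
$$
\frac{CR^\theta}\Lambda(\e R)^\theta\mathfrak m\le C\e^{-1}R^{\gamma+1-\alpha}\,\mathfrak m=C(\e R)^2\mathfrak m .
$$
The first part equals $\int u\cdot\xi\,d\nu_t$, because $K^R$ is odd. Since $|u-u\circ w_\phi|\le C\e R$, the estimates \eqref{eq:drift} and \eqref{eq:c2} give
$$
\int u\cdot\xi\,d\nu_t\le\int(u\cdot\nabla\phi)\circ w_\phi\,d\nu_t+C(\e R)^2\mathfrak m .
$$
The integrand in \eqref{eq:ren} is thus at most $\e R\beta+C(\e R)^2\mathfrak m$. We conclude by using \eqref{eq:c1} and dividing by $\e R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
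Since $d_1\le2$, we may assume that $R$ is small. We choose first $L$, then $A\ge A_0+1$, and last the threshold for $R$. Suppose that on $[0,\tau]\subset[0,T]$,
\begin{equation}\label{eq:boot}
m_{\nu_t}(r)\le Ar^\gamma\quad\text{for }r\ge R,\qquad d_1(\nu_t,\rho_t)\le\sqrt R .
\end{equation}

\textit{Step 1. The field $u$ is Lipschitz.} Let $r_1=R^{1/(2\gamma+2)}$. By \eqref{eq:mcomp}, $m_{\nu_t}(r)\le(2^\gamma A_0+1)r^\gamma$ for $r\ge r_1$. We sum \eqref{H2} over dyadic shells, using \eqref{eq:boot} only below the scale $r_1$:
$$
\|\nabla u_t\|_\infty\le C_2(1+A_0)+C_2Ar_1^{\gamma-\alpha-1},\qquad C_2=C_2(d,\alpha,\gamma,\kappa).
$$
For $R$ small depending on $A$, this is at most $L:=C_2(1+A_0)+1$. We now fix
$$
A=2^{\gamma+1}(A_0+1)(4e^{LT})^\gamma .
$$

\textit{Step 2. Mass does not concentrate.} Let $x_0\in\Omega$ and $R\le r\le e^{-LT}/4$. Let $Y$ be the trajectory of $u$ with $Y(\tau)=x_0$. Set
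$$
\psi_t(x)=c\,r\,\chi\Big(\frac{|x-Y(t)|}{2re^{L(\tau-t)}}\Big),
$$
with $c$ small enough that $|\nabla\psi|\le1$ and $|D^2\psi|\le1/r$. Since $\chi'\le0$ and $u$ is $L$-Lipschitz, we have $\partial_t\psi+u\cdot\nabla\psi\le0$. Take $\Sigma_t=B(Y(t),2re^{LT})$. Summing \eqref{eq:boot} over shells of width $R$ gives $\mathfrak m\le Cr^\gamma$. Lemma~\ref{lem:coarse} then yields
$$
\nu_\tau\big(\overline{B(x_0,r)}\big)\le A_0(2e^{LT}r)^\gamma+CR^{1+\sigma}r^{\gamma-1}\le\big(A_0(2e^{LT})^\gamma+CR^\sigma\big)r^\gamma .
$$
For $r>e^{-LT}/4$ we use $m_{\nu_\tau}\le1$. Altogether, for small $R$,
\begin{equation}\label{eq:imp1}
m_{\nu_\tau}(r)\le2^{-\gamma-1}Ar^\gamma\qquad\text{for all }r\ge R.
\end{equation}

\textit{Step 3. The distance stays of order $R$.} Let $|f|,|\nabla f|\le1$, and let $f_t$ solve $\partial_tf_t+u_t\cdot\nabla f_t=0$ with $f_\tau=f$. Then $|f_t|\le1$ and $|\nabla f_t|\le e^{LT}$. The function $\psi_t=f_t*j_R$ satisfies $|\psi_t-f_t|\le CR$, $|D^2\psi|\le C/R$ and
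$$
|\partial_t\psi+u\cdot\nabla\psi|(x)=\Big|\int\big(u_t(x)-u_t(y)\big)\cdot\nabla f_t(y)\,j_R(x-y)\,dy\Big|\le CR .
$$
We apply Lemma~\ref{lem:coarse} to a fixed multiple of $\psi$, with $\mathfrak m\le1$. We also test the equation for $\rho$ with $\psi$; by \eqref{eq:morrey} it is a continuity equation with the bounded field $K*\rho$. Subtracting, and taking the supremum over $f$, we get
$$
d_1(\nu_\tau,\rho_\tau)\le CR+C\int_0^\tau\int|u_t-K*\rho_t|\,d\rho_t\,dt .
$$
By \eqref{eq:morrey}, $|(K-K^R)*\rho_t|\le CR^{\gamma-\alpha}\le CR$. Moreover, for a suitable Borel vector field $e$ with $|e|\le1$,
$$
\int|K^R*(\nu_t-\rho_t)|\,d\rho_t=\int F\,d(\nu_t-\rho_t),\qquad F(y)=\int K^R(x-y)\cdot e(x)\,d\rho_t(x).
$$
Again by \eqref{eq:morrey}, $|F|+|\nabla F|\le C$, so this term is at most $Cd_1(\nu_t,\rho_t)$. The argument applies at every time up to $\tau$, and Gronwall's lemma gives
\begin{equation}\label{eq:imp2}
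d_1(\nu_\tau,\rho_\tau)\le CR\le\tfrac12\sqrt R .
\end{equation}

\textit{Step 4. Conclusion.} Condition \eqref{eq:boot} holds at $t=0$ and is closed under narrow limits. By \eqref{eq:mcomp} and the continuity of both curves, the bounds \eqref{eq:imp1} and \eqref{eq:imp2} imply \eqref{eq:boot} slightly beyond $\tau$. Hence \eqref{eq:boot} and \eqref{eq:imp2} hold on all of $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:chain}, $\nu^N$ is a renormalized solution for $K_N$. Given $\e>0$, Prohorov's theorem provides a compact subset of $\P(\Omega)$ that contains $\nu^N_0$ with probability at least $1-\e$, for all $N$. By Proposition~\ref{prop:comp}, the renormalized solutions starting from this set form a precompact family. Thus the laws of $\nu^N$ are tight. Skorokhod's representation theorem and Propositions~\ref{prop:comp} and~\ref{prop:cons} give (i).

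For (ii) we may assume that $d_1(\nu_0,\rho_0)<1$. Take any $R\in(0,1]$ with $R^{\gamma+1}\ge d_1(\nu_0,\rho_0)$. By \eqref{eq:mcomp}, $m_{\nu_0}(r)\le(2^\gamma A_0+1)r^\gamma$ for $r\ge R$. Proposition~\ref{prop:stab}, with this larger constant, gives \eqref{eq:dobrushin}. In particular, every renormalized solution starting from $\rho_0$ equals $S_t\rho_0$ on $[0,T]$. Every limit point in (i) therefore has marginal $(S_t)_\#X_0$ at time $t$, and the whole sequence converges.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:riesz}]
Let $g(x)=|x|^{-s}$, $E_N=N^{-2}\sum_{i\ne j}g(x_i-x_j)$ and $G_i=\frac1N\sum_{j\ne i}\nabla g(x_i-x_j)$. Then
$$
\frac{d}{dt}E_N=-\frac2N\sum_i\mathbb MG_i\cdot G_i\le0 .
$$
The particles thus stay apart, and the solution is global. Theorem~\ref{thm:main}(i) applies with $\alpha=1+s$. Along a further subsequence, Skorokhod's theorem allows us to assume that $(\nu^N,E_N(0))$ converges a.s. to a limit $(\rho,E)$ with $E<\infty$. By lower semicontinuity, $\iint_{x\ne y}g(x-y)\,d\rho_td\rho_t\le E$ for all $t$. This implies \eqref{eq:energy}.
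\end{proof}

\section{The Endpoint and Proofs of Theorems~\ref{thm:sharp} and~\ref{thm:sqg}}\label{sec:end}
The bound \eqref{eq:fuse} is saturated by particles arranged along lines. For $\alpha\ge2$ such configurations carry a divergent pressure, which gives the counterexample. For random data in a volume preserving flow, their weight is limited by the entropy.

\subsection{Particles on lines}
\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We place $N=mn^{d-1}$ particles at the points $(y_i,k/n)$, with $1\le i\le m$ and $k\in\{1,\dots,n\}^{d-1}$. Initially $y_i$ is the $(i/m)$-quantile of $\rho_0$, so $\nu_0^N\to\rho_0$ as $m,n\to\infty$. The energy decreases, which excludes collisions. By the symmetries of $g$ and uniqueness, the configuration keeps this form.

We extend the increasing sequence $y_i$ by $y_{i+m}=y_i+1$, and set $a_{il}=y_{i+l}-y_i$. Distinct lines are at distance at least $1/n$. Hence
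$$
\dot y_i=\frac{n^{1-d}}m\sum_{l=1}^{m-1}\big(a_{i-l,l}^{-\alpha}-a_{il}^{-\alpha}\big)+O_n(1),
$$
where the error is bounded independently of $m$. The sequence $v_i=y_i-i/m$ is $m$-periodic. It satisfies $v_{i+j}\ge v_i-j/m$ for $j\ge0$, so $\osc v\le1$. Let $V\le1$ be its variance, and let $z_{il}=ma_{il}/l$, which has mean one in $i$. Summation by parts gives
$$
\frac12\dot V=-\frac{n^{1-d}}{m}\sum_{l=1}^{m-1}\Big(\frac lm\Big)^{1-\alpha}D_l+O_n(1),\qquad D_l=\frac1m\sum_{i=1}^m(z_{il}-1)(1-z_{il}^{-\alpha})\ge0 .
$$
We have $(z-1)(1-z^{-\alpha})\ge(z-1)^2/z$. By the Cauchy--Schwarz inequality,
$$
\sqrt{D_l}\ge\frac1m\sum_i|z_{il}-1|=\frac1l\sum_i|v_{i+l}-v_i| .
$$
The right-hand side is the total variation of the moving average $\frac1l\sum_{j=0}^{l-1}v_{i+j}$. Since $v_{i+j}\ge v_i-j/m$, this average has oscillation at least $\osc v-2l/m\ge\sqrt V-2l/m$. Therefore, whenever $V\ge n^{-2}$,
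$$
\frac12\dot V\le-\frac{n^{-1-d}}{4}\cdot\frac1m\sum_{l\le m/(4n)}\Big(\frac lm\Big)^{1-\alpha}+O_n(1).
$$
Because $\alpha\ge2$, the Riemann sum diverges as $m\to\infty$. We choose $m=m(n)\ge n$ so large that $\dot V\le-n$ whenever $V\ge n^{-2}$. Then $V(t)\le n^{-2}$ for $t\ge1/n$, and at these times $\nu^N_t$ is within $C/n$ of the Lebesgue measure.
\end{proof}

\subsection{SQG point vortices}
For a configuration in $(\T^2)^N$, let $n_k(i)$ be the number of $j\ne i$ with $|x_i-x_j|<2^{-k}$. Let $k_i$ be the largest $k\ge2$ with $n_k(i)\ge2^{-3k/2}N$, and let $k_i=0$ if there is none.

\begin{lemma}\label{lem:ent}
If $N\ge2$ and the configuration has a symmetric density $F$ with $\int F\log F\le HN$, then $\mathbb E\,k_1\le C(1+H)$.
\end{lemma}

\begin{proof}
Define
$$
q_i=\frac12+\sum_{k\ge2}\frac{2^{-k/4}}{10}\cdot\frac1N\sum_{j<i}\frac{\mathbf 1_{\{|x_i-x_j|<2^{-k}\}}}{\pi4^{-k}} .
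$$
The integral of $q_i$ in $x_i$ is at most one, so $\int\prod_iq_i\le1$. Gibbs' inequality gives $\sum_i\mathbb E\log(2q_i)\le(H+\log2)N$, and each summand is nonnegative.

Let $i\ge(N+1)/2$, and condition on $x_i$ and on the unordered set of the other points. Suppose that $k_i\neq0$. By symmetry, the expected fraction of the $n_{k_i}(i)$ neighbours with label less than $i$ is at least $1/2$. With probability at least $1/3$ this fraction is at least $1/4$, and then $q_i\ge2^{k_i/4}/(40\pi)$. Hence $\mathbb E\log(2q_i)\ge c\,\mathbb E\,k_1-C$ for at least $N/2$ indices $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sqg}]
Near the origin, $g$ differs from a positive multiple of $|x|^{-1}$ by a smooth function. The flow conserves the Hamiltonian and the Lebesgue measure. It is therefore a.s. global, and the entropy of the $N$-particle law is constant. By Lemma~\ref{lem:ent}, the random variables
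$$
Z_N=\sup_{t\le T}\frac1{N^2}\sum_{i\ne j}\frac1{|x_i-x_j|}+\int_0^T\frac1N\sum_ik_i\,dt
$$
have bounded expectations. Since $|\frac d{dt}\int\phi\,d\nu^N_t|\le C\|D^2\phi\|_\infty Z_N$, the laws of $\nu^N$ are tight. By Skorokhod's theorem we may assume, along a subsequence, that a.s. $\nu^N\to\rho$ and $Z_N\to Z<\infty$. Then $\rho$ satisfies \eqref{eq:energy} by lower semicontinuity.

Assume \eqref{eq:nocusp}, and fix $\phi\in\A$ and an arbitrarily large $\Lambda$. For every small dyadic $R$ we have $\rho_t\in\U_{\Lambda,R}$ on $[a,b]$. The same then holds for $\nu^N$ with $N$ large, and Lemma~\ref{lem:chain} applies. On the shell $2^{-k-1}\le|x_i-y|<2^{-k}$ we use \eqref{eq:fuse} if $k\le k_i$, and the definition of $k_i$ if $k>k_i$. This gives
\begin{align*}
\iint_{|x-y|<R}|K(x-y)||\xi(x)-\xi(y)|\,d\nu^N_td\nu^N_t&\le\frac CN\sum_i\sum_{2^{-k}\le R}2^k\min\Big(\frac{4\cdot2^{-k}}\Lambda,\frac{n_k(i)}N\Big)\\
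&\le\frac C{\Lambda N}\sum_ik_i+C\sqrt R .
\end{align*}
By Lemma~\ref{lem:env}, the field $\xi-\nabla\phi^*$ is $5$-Lipschitz and bounded by $R$, and $|\G-\int\phi^*d\nu^N_t|\le R^2$. We insert these bounds in \eqref{eq:ren} and let $N\to\infty$. For $a\le t_1\le t_2\le b$ we obtain
\begin{multline*}
\left|\int\phi^*d(\rho_{t_2}-\rho_{t_1})-\frac12\int_{t_1}^{t_2}\iint K^R(x-y)\cdot\big(\nabla\phi^*(x)-\nabla\phi^*(y)\big)\,d\rho_td\rho_t\,dt\right|\\
\le\frac{CZ}\Lambda+C\sqrt R+C\int_a^b\iint|K(x-y)|\min(|x-y|,R)\,d\rho_td\rho_t\,dt .
\end{multline*}
We let $R\to0$, using \eqref{eq:energy} and dominated convergence, and then $\Lambda\to\infty$. This proves \eqref{eq:weak} for $\phi^*$, and Lemma~\ref{lem:star} completes the proof.
\end{proof}

\end{document}
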